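\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\GG{\mathbb G}
\newcommand\G{\boldsymbol G}
\newcommand\M{\boldsymbol M}
\newcommand\HH{\boldsymbol H}
\newcommand\Erw{\mathbb E}
\newcommand\pr{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\one{\boldsymbol 1}
\newcommand\eul{\mathrm e}
\newcommand\whp{w.h.p.}
\newcommand\scal[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{The fractional chromatic number of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $d\geq3$ the fractional chromatic number of the random $d$-regular graph is asymptotically the larger of its two obvious lower bounds: the reciprocal of the limiting independence ratio $\alpha_d$, and the fractional chromatic number of a shortest odd cycle.
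For large $d$ this yields an explicit formula and closes a gap of order $d/\log^2d$.
More generally, binomial random graphs, block models, random lifts and random graphs with given degrees carry a random independent set that contains almost every vertex $v$ with probability $\alpha_{\deg v}-o(1)$.
These constants are optimal for every degree.
The proof combines the interpolation method with a switching argument, which shows that an obstruction to a fractional colouring can be taken to be local.
\hfill{\em MSC: 05C80, 05C72}
\end{abstract}

\maketitle

\section{Introduction}\label{Sec_intro}

\subsection{Motivation and background}
Symmetry often reduces one optimisation problem to another, and fractional colouring is a standard example.
The {\em fractional chromatic number} $\chi_f(G)$ is the least $c$ such that some probability distribution on the independent sets of $G$ covers each vertex with probability at least $1/c$.
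Suppose that $G$ has $n$ vertices, at least one edge, independence number $\alpha(G)$ and odd girth $g$, the length of a shortest odd cycle. Then
\begin{equation}\label{eqLower}
\chi_f(G)\geq\max\Big\{\frac n{\alpha(G)},\ \frac{2g}{g-1}\Big\},
\end{equation}
where the second term is read as $2$ if $G$ is bipartite.
If $G$ is vertex-transitive, a random automorphic image of a maximum independent set shows that $\chi_f(G)=n/\alpha(G)$.
The random $d$-regular graph $\GG(n,d)$ with $d\geq3$ has no non-trivial automorphism \whp, yet it looks the same from nearly every vertex.
Does this weak form of symmetry force equality in \eqref{eqLower}?

The lower bound is well understood.
Bayati, Gamarnik and Tetali~\cite{BGT} proved that $\alpha(\GG(n,d))/n$ converges in probability to a constant $\alpha_d$ for each $d\geq3$.
By a result of Frieze and \L uczak~\cite{FL},
\begin{equation}\label{eqAlpha}
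\alpha_d=\frac{2(\Lambda_d+1+o_d(1))}d,\qquad\mbox{where}\quad\Lambda_d=\log d-\log\log d-\log2
\end{equation}
and $o_d(1)$ vanishes as $d\to\infty$.
For all large $d$, Ding, Sly and Sun~\cite{DSS} determined $\alpha_d$ exactly, confirming the `1RSB' formula from statistical physics.

Upper bounds on $\chi_f$ have come from two sources.
The first is the chromatic number.
Results of Achlioptas and Naor~\cite{AN} and of Kemkes, P\'erez-Gim\'enez and Wormald~\cite{KPW} show that for $\GG$ either the binomial random graph $\GG(n,d/n)$ or $\GG(n,d)$,
\begin{equation}\label{eqChi}
\chi(\GG)=\frac d{2(\Lambda_d+o_d(1))}\qquad\mbox{\whp}
\end{equation}
This exceeds $1/\alpha_d$ by about $d/(2\log^2d)$.
The second source is local algorithms, which automatically treat all vertices with tree-like neighbourhoods alike.
In this way Kardo\v s, Kr\'al' and Volec~\cite{KKV} obtained $\chi_f\leq2.2978$ for cubic graphs of large girth, and Cs\'oka~\cite{Csoka} improved the bound to $2.2456$; by comparison, $1/\alpha_3\geq2.218$~\cite{Harangi}.
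But for large $d$ local algorithms miss the independence ratio by a factor of two~\cite{GS,RV}.
Thus, the largest independent sets are non-local objects, and it is conceivable that all of them neglect the same part of the graph.
To our knowledge the asymptotic value of $\chi_f(\GG(n,d))$ has not been determined for any $d\geq3$.

In this paper we show that \eqref{eqLower} is asymptotically tight for every $d\geq3$, as a special case of a theorem on a wide class of sparse random graphs.
We use the interpolation method, with which Ayre, Coja-Oghlan and Greenhill~\cite{ACG} proved lower bounds on the chromatic number.
They showed that replacing the edges of a random graph by links to an auxiliary system can only increase the free energy.
We read an inequality of this kind as a statement about the linked system: a random graph that consists of several interconnected parts has independent sets at least as good as those of separate random regular graphs on the parts.
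Read this way, interpolation proves that colourings exist.

We state the results for regular graphs first and then turn to other models.
Section~\ref{Sec_related} discusses related work, and Section~\ref{Sec_outline} outlines the proofs.

\subsection{The random regular graph}
Throughout, $g$ denotes the odd girth of the graph under consideration.

\begin{theorem}\label{Thm_reg}
For every $d\geq3$ we have
$$\chi_f(\GG(n,d))=\max\Big\{\frac1{\alpha_d},\ \frac{2g}{g-1}\Big\}+o(1)\qquad\mbox{\whp}$$
\end{theorem}

The numbers of cycles of lengths $j=3,4,\ldots$ are asymptotically independent Poisson variables with means $(d-1)^j/(2j)$~\cite{Bollobas}.
Hence, $\chi_f(\GG(n,d))$ converges in distribution.
The limit is the constant $1/\alpha_d$ if $\alpha_d\leq1/3$, and it is random otherwise.
For instance, the computer-assisted bounds from~\cite{Csoka,Harangi} give $4/9<\alpha_3<5/11$, so that the limit for cubic graphs takes the five values in Table~\ref{Tab}.

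\begin{table}[h!]
\begin{tabular}{|c|c|c|c|c|c|}\hline
odd girth&$3$&$5$&$7$&$9$&$\geq11$\\\hline
$\chi_f$&$3$&$5/2$&$7/3$&$9/4$&$1/\alpha_3$\\\hline
\end{tabular}\\[3mm]
\caption{The limiting values of $\chi_f(\GG(n,3))$.}\label{Tab}
\end{table}

For large degrees, \eqref{eqAlpha} and \eqref{eqChi} lead to the following statement.

\begin{corollary}\label{Cor_reg}
For all large $d$, $\chi_f(\GG(n,d))$ converges in probability to the reciprocal of the 1RSB formula for the independence ratio from~\cite{DSS}.
Moreover, $\chi(\GG(n,d))-\chi_f(\GG(n,d))=(1+o_d(1))\,d/(2\log^2d)$ \whp
\end{corollary}

\subsection{The binomial random graph and other models}
When the degrees vary, it is natural to let the probability of covering a vertex depend on its degree.
Set $\alpha_0=1$ and $\alpha_1=\alpha_2=1/2$.

Call a random simple graph $\GG$ on $V=[n]$ {\em block-uniform} if there is a partition $V_1,\ldots,V_k$ of $V$, with $k$ independent of $n$, such that $\pr[\GG=G]$ depends only on the numbers $d_j(v)$ of neighbours that the vertices $v$ have in the blocks $V_j$.
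Call $\GG$ {\em sparse} if
\begin{equation}\label{eqSparse}
\lim_{\Delta\to\infty}\limsup_{n\to\infty}\frac1n\,\Erw\sum_{v\in V}\deg v\cdot\one\{\deg v>\Delta\}=0.
\end{equation}
Examples include $\GG(n,d)$, $\GG(n,d/n)$, uniformly random graphs with a given degree sequence that satisfies \eqref{eqSparse}, and stochastic block models with given communities and bounded expected degrees.
Another example is the {\em random lift} of a fixed simple graph $H$ on $[k]$.
Here the blocks have equal sizes, and $V_i,V_j$ are joined by an independent uniformly random perfect matching for each edge $ij$ of $H$.

\begin{theorem}\label{Thm_gen}
Let $\GG$ be sparse and block-uniform and let $\eps>0$.
Then \whp\ there is a probability distribution on the independent sets of $\GG$ that covers each vertex $v$, with at most $\eps n$ exceptions, with probability at least $\alpha_{\deg v}-\eps$.
\end{theorem}

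None of the constants $\alpha_j$ can be increased, as the example $\GG=\GG(n,j)$ shows.
In the three main models we can dispense with exceptional vertices, and a bounded number of colours suffices.

\begin{theorem}\label{Thm_all}
Let $\GG$ be $\GG(n,d)$, $\GG(n,d/n)$ or the random lift of a fixed graph.
For every $\eps>0$ there is an integer $Q$ such that \whp\ $\GG$ has independent sets $I_1,\ldots,I_Q$ with
$$\frac1Q\sum_{i=1}^Q\one\{v\in I_i\}\geq\min\Big\{\alpha_{\deg v},\ \frac{g-1}{2g}\Big\}-\eps\qquad\mbox{for all }v\in V.$$
\end{theorem}

The sequence $(\alpha_j)_{j\geq0}$ is non-increasing (see \eqref{eqMatchings} below).
Therefore, the formula from Theorem~\ref{Thm_reg} is an upper bound on $\chi_f$ for the random lift of any graph of maximum degree at most $d$.
For the binomial random graph we obtain the following expansion.

\begin{corollary}\label{Cor_ER}
W.h.p.\ $\chi_f(\GG(n,d/n))=d/(2(\Lambda_d+1+o_d(1)))$.
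\end{corollary}

\noindent
We do not determine $\chi_f(\GG(n,d/n))$ exactly for fixed $d$.
The first bound in \eqref{eqLower} is not tight in this model, because deleting the isolated vertices improves it.

\subsection{Related work}\label{Sec_related}
Fractional colourings with degree-dependent demands were studied systematically by Kelly and Postle~\cite{KP}.
Proving one of their conjectures, Martinsson and Steiner~\cite{MS} showed that every triangle-free graph has a random independent set that covers each vertex of degree $j$ with probability at least $(1-o_j(1))\log j/j$; see~\cite{Davies} for recent extensions.
On random graphs Theorem~\ref{Thm_gen} doubles this bound.
Independent sets and colourings of random lifts were first investigated by Amit, Linial and Matou\v sek~\cite{ALM}.
Nir and P\'erez-Gim\'enez~\cite{NP} extended the upper bound in \eqref{eqChi} to random lifts of $d$-regular graphs.

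The interpolation method originates in the work of Guerra and Toninelli~\cite{Guerra,GT}.
It was carried over to sparse models by Franz and Leone~\cite{FrL} and by Panchenko and Talagrand~\cite{PT}, whose scheme underlies~\cite{ACG}.
Upper bounds on $\alpha_d$ were derived by interpolation in~\cite{Harangi,LO}.
We use the discrete form of the method due to Bayati, Gamarnik and Tetali~\cite{BGT} and Salez~\cite{Salez}.
In particular, Lemmas~\ref{Lem_step} and~\ref{Lem_walk} adapt Salez's random walk argument from two sets of vertices to many classes of half-edges.
For a single block, his inequality already implies the averaged bound $\alpha(\GG)\geq\sum_v\alpha_{\deg v}-o(n)$.
A comparison in a similar spirit for multi-species spin glasses is due to Bates and Sohn~\cite{BS}.

All of these arguments concern an objective function that is fixed before the disorder is sampled.
By linear programming duality, $\chi_f$ involves vertex weights that are chosen {\em after} the graph has been seen.
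The main new ingredient of this paper, Proposition~\ref{Prop_local}, reduces such weights to local ones.
Its proof uses Enflo's inequality on the discrete cube~\cite{Enflo}.
It is loosely inspired by the connection between chaos and multiple near-optimal states in Gaussian models~\cite{Chatterjee}.
The fact that conditioning on local neighbourhoods leaves a configuration model goes back to Bordenave and Caputo~\cite{BC}.
Finally, our treatment of exceptional vertices combines the sparsity of small sets, as in \L uczak's work~\cite{Luczak}, with a standard argument on long paths of vertices of degree two (see~\cite{GGH}) and with Baker's layering technique~\cite{Baker}.

\subsection{Preliminaries and notation}
Unless they carry a subscript, asymptotic symbols refer to $n\to\infty$ along the admissible values of $n$.
We write $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_1$ for the $\ell_1$-norm.
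In a multigraph, a vertex with a loop belongs to no independent set.
For $w\in[0,1]^V$ let $\alpha(G,w)$ be the maximum of $\sum_{v\in I}w_v$ over all independent sets $I$ of $G$.

We need two known facts.
First, let $\gamma$ be uniformly distributed on a product of symmetric groups that act on $N$ points in total.
If composing $\gamma$ with a transposition changes $F(\gamma)$ by at most $c$, then Azuma's inequality gives
\begin{equation}\label{eqAzuma}
\pr\big[|F(\gamma)-\Erw F(\gamma)|>s\big]\leq2\exp(-s^2/(2c^2N)).
\end{equation}

Second, let $\HH(N,d)$ be the union of $d$ independent uniformly random maximum matchings of the complete graph on $N$ vertices.
Then for every fixed $d\geq0$,
\begin{equation}\label{eqMatchings}
\Erw\,\alpha(\HH(N,d))=(\alpha_d+o_N(1))N.
\end{equation}
Indeed, by deleting one vertex we can reduce to even $N$.
The cases $d\leq2$ are clear, as the union of two matchings is bipartite.
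For $d\geq3$ the multigraph $\HH(N,d)$ is simple with probability bounded away from zero.
Conditioned on being simple it is contiguous with $\GG(N,d)$, i.e., the same events hold \whp\ in both models~\cite{Janson95,MRRW}.
Thus, \eqref{eqMatchings} follows from the definition of $\alpha_d$ and \eqref{eqAzuma}.

\section{Outline}\label{Sec_outline}

\noindent
In this section we deduce the three theorems from three propositions, which are proved in Sections~\ref{Sec_local}--\ref{Sec_patch}.

\subsection{A canonical obstruction}
For a multigraph $G$ on $V$ let $P(G)\subset[0,1]^V$ be the convex hull of the indicator vectors of its independent sets.
Note that $0\leq z'\leq z\in P(G)$ implies $z'\in P(G)$.
Fix a vector of demands $a\in[0,1]^V$.
If $a\notin P(G)$, then some weight vector separates $a$ from $P(G)$.
There are too many candidates for a union bound, so we single out a canonical one.
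Let $x(G)$ be the unique point of $P(G)$ that is closest to $a$.

\begin{lemma}\label{Lem_proj}
\begin{enumerate}
\item[(i)] The vector $w=a-x(G)$ lies in $[0,1]^V$, and $\|w\|^2=\scal wa-\alpha(G,w)$.
\item[(ii)] If $G'$ is obtained from $G$ by deleting $j$ edges, with $a$ unchanged, then $\|x(G)-x(G')\|^2\leq j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $x=x(G)$ and $x'=x(G')$.
The coordinatewise minimum of $x$ and $a$ lies in $P(G)$ and is at least as close to $a$ as $x$ is. Hence, $x\leq a$.
Since $\scal w{z-x}\leq0$ for all $z\in P(G)$, we have $\alpha(G,w)=\scal wx=\scal wa-\|w\|^2$. This proves (i).

Because $x\in P(G)\subset P(G')$, we have $\|x-x'\|^2\leq\|a-x\|^2-\|a-x'\|^2$.
Setting $x'$ to zero at one endpoint of each deleted edge produces a point of $P(G)$.
Thus, $\|a-x\|^2\leq\|a-x'\|^2+j$, and (ii) follows.
\end{proof}

Our goal is to show that the {\em deficit}
$$D(G)=\min_{z\in P(G)}\sum_{v\in V}(z_v-\alpha_{\deg v})^2$$
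has expectation $o(n)$.

\subsection{Local weights}
We work in a configuration model with blocks.
Fix $k,\Delta\geq1$ and a partition $V_1,\ldots,V_k$.
Each vertex $v\in V_i$ is given a {\em signature} $(i,d_1(v),\ldots,d_k(v))$ with $\deg v=\sum_jd_j(v)\leq\Delta$.
It owns the half-edges $(v,p)$, $1\leq p\leq\deg v$, and we call $p$ the {\em port}.
The first $d_1(v)$ of these half-edges are of {\em kind} $(i,1)$, the next $d_2(v)$ are of kind $(i,2)$, and so on.
A perfect matching of the half-edges is {\em admissible} if it joins kind $(i,j)$ to kind $(j,i)$ for all $i,j$.
Assuming that admissible matchings exist, let $\M$ be a uniformly random one and let $\G$ be the resulting multigraph.

We view a matching $M$ as an involution, so that a permutation $\gamma$ of the half-edges acts by $M\mapsto\gamma M\gamma^{-1}$.
The permutations that preserve kinds act transitively on the admissible matchings, and a transposition replaces at most two edges.
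Hence, \eqref{eqAzuma} applies to $\M$.
All error terms concerning $\G$ are uniform over the partitions and signatures with the given $k,\Delta$.

The {\em $0$-type} $t_0(v)$ of a vertex is its signature.
Inductively, the {\em $(r+1)$-type} $t_{r+1}(v)$ consists of $t_r(v)$ and, for each port $p$ of $v$, the pair $(t_r(v'),p')$, where $(v',p')$ is the partner of $(v,p)$.
The number of possible $r$-types is bounded in terms of $k,\Delta,r$.
Let $\Pi_r$ be the orthogonal projection that averages a vector in $\mathbb R^V$ over each set of vertices of equal $r$-type in $\G$.

Although $x(\G)$ is defined by a global optimisation problem, it is nearly determined by the types.

\begin{proposition}\label{Prop_local}
Suppose that $a_v$ depends only on the signature of $v$.
Then for every fixed $R\geq2$,
$$\Erw\|x(\G)-\Pi_Rx(\G)\|^2\leq\frac{(\Delta+16)n}{\sqrt R}+o(n).$$
\end{proposition}

\noindent
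The idea is that two vertices of the same $r$-type trade places if we switch all the edges that leave their depth-$r$ neighbourhoods.
After a slight smoothing, which Lemma~\ref{Lem_proj}(ii) permits, the squared influences of all edges on a given coordinate of $x$ have a bounded sum.
Hence, for some $r\leq R$ the edges at distance $r$ have little influence in total.
The proof is in Section~\ref{Sec_local}.

\subsection{The interpolation scheme}
It remains to rule out local obstructions.
Let $\mathcal W_R$ be the random set of all $w\in[0,1]^V$ with $\Pi_Rw=w$.

\begin{proposition}\label{Prop_inter}
Let $a_v=\alpha_{\deg v}$. For every fixed $R\geq1$,
$$\Erw\Big[\max_{w\in\mathcal W_R}\big(\scal wa-\alpha(\G,w)\big)\Big]=o(n).$$
\end{proposition}

\noindent
To prove this we condition on the $R$-types, which makes $\mathcal W_R$ deterministic, and sort the half-edges into classes by type and port.
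Then we remove the edges between distinct classes one by one, each time inserting an edge inside one of the two classes instead.
In each step the expected optimum drops by the integral of a square, up to a negligible error.
(In the notation of~\cite{ACG}, the edges between two classes play the role of the external fields $a_i$, and the edges inside the two classes correspond to the constraints $e_i$ and $b_i$.)
At the end, the vertices of each type span a separate random regular graph on which $w$ is constant, and \eqref{eqMatchings} applies.
The details are in Section~\ref{Sec_inter}.

\begin{corollary}\label{Cor_deficit}
Every sparse block-uniform random graph satisfies $\Erw D(\GG)=o(n)$.
\end{corollary}
\begin{proof}
We begin with $\G$. Let $a_v=\alpha_{\deg v}$, $w=a-x(\G)$ and $w'=\Pi_Rw\in\mathcal W_R$.
As $\Pi_Ra=a$, we have $\scal wa=\scal{w'}a$ and $\|w-w'\|=\|x(\G)-\Pi_Rx(\G)\|$.
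Lemma~\ref{Lem_proj}(i) gives
$$D(\G)=\scal wa-\alpha(\G,w)\leq\scal{w'}a-\alpha(\G,w')+\|w-w'\|_1.$$
Thus, Propositions~\ref{Prop_local} and~\ref{Prop_inter} and Cauchy--Schwarz yield $\Erw D(\G)\leq(\Delta+16)^{1/2}R^{-1/4}n+o(n)$.
Since $R$ is arbitrary, $\Erw D(\G)=o(n)$.

Next, suppose that some simple graph realises the signatures. Then $\G$ is simple with probability at least $c(k,\Delta)>0$.
Indeed, $\G$ is the union of boundedly many independent configuration models with bounded degrees, an ordinary one on each block and a bipartite one on each pair of blocks.
Each of them is simple with probability bounded away from zero once its number of edges is large~\cite{Bollobas,Janson14}, and the same is trivially true if it has boundedly many edges.
Given that it is simple, $\G$ is uniformly distributed.
Consequently, the uniformly random simple graph with the given signatures has expected deficit $o(n)$.

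Finally, let $S$ be the set of vertices of $\GG$ of degree greater than $\Delta$, let $X=\sum_{v\in S}\deg v$, and obtain $\GG'$ by deleting all edges that meet $S$.
Given the numbers $d_j(v)$ and the deleted edges, $\GG'$ is uniform among the simple graphs with its signatures.
Hence, $\Erw D(\GG')=o(n)$.
Setting the minimiser for $D(\GG')$ to zero on $S$ produces a point of $P(\GG)$.
Its value or the demand changes at no more than $2X$ vertices, so $D(\GG)\leq D(\GG')+2X$.
Now let $n\to\infty$ and then $\Delta\to\infty$, using \eqref{eqSparse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_gen}]
By Corollary~\ref{Cor_deficit} we have $D(\GG)\leq\eps^3n$ \whp\
In this case the minimiser $z\in P(\GG)$ satisfies $z_v<\alpha_{\deg v}-\eps$ for at most $\eps n$ vertices.
\end{proof}

\subsection{Exceptional vertices}
A single uncovered vertex spoils a fractional colouring, so the exceptions need to be repaired.
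This is where the odd girth enters.
Write $\beta=(g-1)/(2g)$, with $\beta=1/2$ for bipartite graphs.
The {\em coverage} of a list of sets is the average of their indicator vectors.

\begin{proposition}\label{Prop_patch}
Let $\GG$ be as in Theorem~\ref{Thm_all} and let $\eps>0$.
There are $\zeta>0$ and an integer $Q_0$ such that the following holds \whp\
For every list of $A$ independent sets with coverage $z$ and every $B\subset V$ with $|B|\leq\zeta n$, there is a list of $AQ_0$ independent sets whose coverage $z'$ satisfies
$$z_v'\geq\beta-\eps\quad(v\in B),\qquad z_v'\geq\min\{z_v,\beta\}-\eps\quad(v\notin B).$$
\end{proposition}

\noindent
The proof is in Section~\ref{Sec_patch}.

\begin{proof}[Proof of Theorem~\ref{Thm_all}]
Take $\zeta,Q_0$ from Proposition~\ref{Prop_patch}, fix an integer $A\geq1/(\zeta\eps^2)$ and let $a_v=\alpha_{\deg v}$.
By Corollary~\ref{Cor_deficit}, $D(\GG)\leq n/(2A)$ \whp\
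Sample $A$ independent sets independently from a distribution with mean $x(\GG)$.
The expectation of $\|z-a\|^2$ for their coverage $z$ is at most $D(\GG)+n/(4A)$.
Hence, some list satisfies $\|z-a\|^2\leq n/A$, and then $B=\{v:z_v<a_v-\eps\}$ has at most $\zeta n$ elements.
Proposition~\ref{Prop_patch} yields the assertion with $Q=AQ_0$ and with $2\eps$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_reg}]
The lower bound follows from \eqref{eqLower} and the definition of $\alpha_d$.
For every small $\eps>0$, Theorem~\ref{Thm_all} shows that $\chi_f(\GG(n,d))\leq1/(\min\{\alpha_d,\beta\}-\eps)$ \whp\
Since $\alpha_d>0$ and $\beta\geq1/3$, the upper bound follows.
\end{proof}

\noindent
Corollaries~\ref{Cor_reg} and~\ref{Cor_ER} are derived in Section~\ref{Sec_asymp}.

\section{Locality}\label{Sec_local}

\noindent
In this section we prove Proposition~\ref{Prop_local}.
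The signatures, and hence $a$, stay fixed even when edges are deleted.

\subsection{Smoothing}
Fix $0<\delta<1$.
For a multigraph $G$ on $V$ obtain $G_\delta$ by deleting each edge independently with probability $\delta$, and let
$$y(G)=\Erw[x(G_\delta)],\qquad\nabla_ey(G)=y(G)-y(G-e).$$
Here the expectation is over the deletions only, and $\nabla_ey(G)=0$ if $e$ is not an edge of $G$.
Since the closest point is unique, every permutation $\pi$ of $V$ that preserves signatures satisfies
\begin{equation}\label{eqEquiv}
y_{\pi(v)}(\pi G)=y_v(G).
\end{equation}

\begin{lemma}\label{Lem_smooth}
If $G$ has maximum degree at most $\Delta$, then $\|x(G)-y(G)\|^2\leq\delta\Delta n/2$, and for every vertex $u$,
\begin{equation}\label{eqBessel}
\sum_{e}(\nabla_ey_u(G))^2\leq1/\delta.
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from Lemma~\ref{Lem_proj}(ii) and Jensen's inequality.
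Let $\xi_e$ indicate that $e$ is retained and let $X=x_u(G_\delta)\in[0,1]$.
Then
$$\nabla_ey_u(G)=\Erw[X]-\Erw[X\mid\xi_e=0]=\Cov(X,\xi_e)/\delta.$$
The $\xi_e$ are independent with variance $\delta(1-\delta)$.
Therefore, Bessel's inequality gives $\sum_e\Cov(X,\xi_e)^2\leq\delta$.
\end{proof}

\subsection{Switching}
Fix $r\geq1$.
Let $T_r(u)$ consist of the vertices of $\G$ within distance $r$ of $u$ and of the edges that have an endpoint within distance $r-1$ of $u$.
We regard these edges as pairs of half-edges, so that $T_r(u)$ determines $t_r(u)$.
Call $u,v$ {\em twins}, in symbols $u\sim v$, if $t_r(u)=t_r(v)$ and $T_r(u),T_r(v)$ are vertex-disjoint trees.

If $u\sim v$, then following equal sequences of ports from $u$ and from $v$ defines an isomorphism $\varphi:T_r(u)\to T_r(v)$ that preserves signatures and ports.
Let $h_1,\ldots,h_b$ be the half-edges at vertices of $T_r(u)$ that are not used by $T_r(u)$.
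They all belong to vertices at distance exactly $r$ from $u$.
Let $h_i'=\varphi(h_i)$, and let $e_i,e_i'$ be the edges of $\G$ that contain $h_i,h_i'$.

\begin{lemma}\label{Lem_switch}
Let $\mathcal T=(T_r(u),T_r(v))$. On the event $u\sim v$,
$$\Erw\big[(y_u(\G)-y_v(\G))^2\mid\mathcal T\big]\leq8\sum_{i=1}^b\Erw\big[(\nabla_{e_i}y_u(\G))^2+(\nabla_{e_i'}y_u(\G-e_i))^2\mid\mathcal T\big].$$
\end{lemma}
\begin{proof}
Throughout we condition on $\mathcal T$.
Then $\M$ is uniform among the admissible matchings that contain the edges of the two trees.
For $S\subset[b]$ let $\gamma_S$ be the product of the disjoint transpositions $(h_i\,h_i')$, $i\in S$, and let $\G^S$ be the multigraph of $\gamma_S\M\gamma_S$.
The permutation $\gamma_S$ preserves kinds and fixes the half-edges used by the trees.
Hence, $\gamma_S\M\gamma_S$ has the same distribution as $\M$.

Let $\pi$ exchange each vertex $z$ of $T_r(u)$ with $\varphi(z)$ and fix all other vertices.
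On half-edges $\pi$ acts as $\gamma_{[b]}\gamma'$, where $\gamma'$ exchanges the half-edges used by the two trees and therefore commutes with $\M$.
Thus, $\G^{[b]}=\pi\G$, and \eqref{eqEquiv} gives $y_u(\G^{[b]})=y_v(\G)$.

Enflo's inequality states that every real function $F$ on the subsets of $[b]$ satisfies
$$2^{-b}\sum_S\big(F(S)-F([b]\setminus S)\big)^2\leq2^{-b}\sum_S\sum_{i=1}^b\big(F(S)-F(S\triangle\{i\})\big)^2.$$
(In terms of Fourier--Walsh coefficients the two sides are $4\sum_{|J|\text{ odd}}\hat F(J)^2$ and $4\sum_J|J|\hat F(J)^2$.)
We apply this to $F(S)=y_u(\G^S)$ and take expectations.
By the invariance of $\M$ all sets $S$ contribute equally, and so
\begin{equation}\label{eqEnflo}
\Erw(y_u(\G)-y_v(\G))^2\leq\sum_{i=1}^b\Erw\big(y_u(\G)-y_u(\G^{\{i\}})\big)^2.
\end{equation}

Deleting the edges that contain $h_i$ and $h_i'$ turns both $\G$ and $\G^{\{i\}}$ into the same multigraph $\G-e_i-e_i'$.
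Using $(s+t)^2\leq2s^2+2t^2$ and the invariance once more, we see that the $i$th summand in \eqref{eqEnflo} is at most
$$4\,\Erw\big(y_u(\G)-y_u(\G-e_i-e_i')\big)^2=4\,\Erw\big(\nabla_{e_i}y_u(\G)+\nabla_{e_i'}y_u(\G-e_i)\big)^2.$$
A second application of $(s+t)^2\leq2s^2+2t^2$ completes the proof.
\end{proof}

Let $\partial_ru$ be the set of half-edges at the vertices at distance exactly $r$ from $u$, and write $e(h)$ for the edge that contains $h$.

\begin{lemma}\label{Lem_sphere}
For every fixed $r\geq1$,
$$\Erw\|y(\G)-\Pi_ry(\G)\|^2\leq4\,\Erw\sum_{u\in V}\sum_{h\in\partial_ru}(\nabla_{e(h)}y_u(\G))^2+o(n).$$
\end{lemma}
\begin{proof}
Write $y=y(\G)$.
Let $U_t$ be the set of vertices of $r$-type $t$ and define the deterministic numbers
$$\lambda_t=1/(\Erw|U_t|+n^{2/3})\leq n^{-2/3}.$$
A transposition of half-edges alters the $r$-types of $O(1)$ vertices.
Hence, by \eqref{eqAzuma} the event $\mathcal E$ that $\big||U_t|-\Erw|U_t|\big|\leq n^{2/3}$ for all $t$ has probability $1-\exp(-\Omega(n^{1/3}))$.
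All quantities below are polynomially bounded, so the complement of $\mathcal E$ contributes $o(1)$ to their expectations.
On $\mathcal E$ we have $\lambda_t|U_t|\leq1$ and
$$|U_t|-\lambda_t|U_t|^2=\lambda_t|U_t|\,(1/\lambda_t-|U_t|)\leq2n^{2/3}.$$
Therefore, on $\mathcal E$,
\begin{equation}\label{eqVar}
\|y-\Pi_ry\|^2=\sum_{t:U_t\neq\emptyset}\frac1{2|U_t|}\sum_{u,v\in U_t}(y_u-y_v)^2\leq\frac12\sum_t\lambda_t\sum_{u,v\in U_t}(y_u-y_v)^2+O(n^{2/3}).
\end{equation}

Next, the expected number of half-edges on cycles of length at most $2r$, including loops and double edges, is $O(1)$.
To see this, let $h$ be one of the $N$ half-edges of some kind, and explore $\G$ to depth $2r$ from the vertex of $h$ along the other half-edges.
If $h$ lies on such a cycle, then it is among the $O(1)$ partners that are revealed.
For large $N$ each of them equals $h$ with conditional probability at most $1/(N-O(1))$.
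So $h$ lies on a short cycle with probability $O(1/N)$, a bound that is trivial for bounded $N$. Summing over $h$ proves the claim.

If $u,v$ have the same $r$-type but are not twins, then $\dist(u,v)\leq2r$, or one of them is within distance $r$ of a cycle of length at most $2r$.
The expected number of such pairs is thus $O(n)$, and they contribute $O(n^{1/3})$ to the expectation of the right side of \eqref{eqVar}.
Since $\mathcal T$ determines both $\lambda_{t_r(u)}$ and whether $u\sim v$, Lemma~\ref{Lem_switch} now gives
\begin{equation}\label{eqTwo}
\Erw\|y-\Pi_ry\|^2\leq4\,\Erw\sum_{(u,v):\,u\sim v}\lambda_{t_r(u)}\sum_{i=1}^b\Big((\nabla_{e_i}y_u(\G))^2+(\nabla_{e_i'}y_u(\G-e_i))^2\Big)+o(n).
\end{equation}

The half-edges $h_i\in\partial_ru$ and the edges $e_i$ do not depend on $v$.
As $\lambda_t|U_t|\leq1$ on $\mathcal E$, the first squares in \eqref{eqTwo} contribute at most the main term of the lemma, up to $o(1)$.
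Concerning the second squares, fix $u$ and $i$.
Any given edge equals $e_i'$ for only $O(1)$ vertices $v$, because $v$ must be within distance $r$ of it.
Hence, \eqref{eqBessel} applied to $\G-e_i$ shows that the sum over $v$ of $(\nabla_{e_i'}y_u(\G-e_i))^2$ is $O(1/\delta)$.
Since there are $O(n)$ pairs $(u,i)$ and $\lambda_t\leq n^{-2/3}$, the second squares contribute $O(n^{1/3}/\delta)=o(n)$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_local}}
Write $x=x(\G)$ and $y=y(\G)$.
The $R$-types refine the $r$-types for $r\leq R$, so $\|y-\Pi_Ry\|\leq\|y-\Pi_ry\|$.
Moreover, the sets $\partial_1u,\ldots,\partial_Ru$ are disjoint and each edge has two half-edges.
Averaging Lemma~\ref{Lem_sphere} over $r=1,\ldots,R$ and applying \eqref{eqBessel}, we obtain
$$\Erw\|y-\Pi_Ry\|^2\leq\frac{8n}{\delta R}+o(n).$$
Together with Lemma~\ref{Lem_smooth} this yields
$$\Erw\|x-\Pi_Rx\|^2\leq\Erw\|x-\Pi_Ry\|^2\leq2\,\Erw\|x-y\|^2+2\,\Erw\|y-\Pi_Ry\|^2\leq\delta\Delta n+\frac{16n}{\delta R}+o(n).$$
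The choice $\delta=R^{-1/2}$ completes the proof.\qed

\section{Interpolation}\label{Sec_inter}

\noindent
In this section we prove Proposition~\ref{Prop_inter}.

\subsection{Conditioning on the types}
Partition the half-edges $(v,p)$ into {\em classes} $C_1,\ldots,C_L$ according to the pair $(t_R(v),p)$. Thus, $L=O(1)$.
The {\em profile} of a matching, perfect or not, is the array $m=(m_{ij})$, indexed by unordered pairs, that counts the edges between $C_i$ and $C_j$; we allow $i=j$.
The group $\Gamma$ of permutations that preserve every class acts transitively on the matchings with a given profile.

\begin{lemma}\label{Lem_cond}
Given the $R$-types of all vertices and the profile of $\M$, the matching $\M$ is uniform among all matchings with that profile.
\end{lemma}
\begin{proof}
Let $M$ be admissible, define $\Gamma$ by the types of $M$, and let $M'=\gamma M\gamma^{-1}$ with $\gamma\in\Gamma$.
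The class of a half-edge determines its kind, so $M'$ is admissible.
By transitivity it suffices to show that $M$ and $M'$ induce the same $r$-types for all $r\leq R$.
This is clear for $r=0$. Assume that it holds for some $r<R$, and let $h$ be a half-edge.
The half-edges $h$ and $\gamma^{-1}h$ have the same port, and their vertices have the same $(r+1)$-type under $M$.
Hence, $Mh$ and $M\gamma^{-1}h$ agree in their ports and in the $r$-types of their vertices.
Since $\gamma$ preserves these data, the same is true of $Mh$ and $M'h$.
Thus, the $(r+1)$-types agree.
\end{proof}

From now on we condition on the types, and we fix $w\in\mathcal W_R$.
For a profile $m$ let $\G_m$ be the multigraph on $V$ formed by a uniformly random matching with profile $m$; admissibility is no longer required.
Unmatched half-edges are called {\em free}.
Let
$$f(m)=\Erw\,\alpha(\G_m,w)\in[0,n],$$
and let $\one_{ij}$ be the profile of a single edge between $C_i$ and $C_j$.

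Suppose that $m+\one_{ij}$ is a profile.
Joining a uniformly random pair of distinct free half-edges of $\G_m$, one from $C_i$ and one from $C_j$, produces a random matching whose distribution is $\Gamma$-invariant.
The result is therefore distributed as $\G_{m+\one_{ij}}$.
In particular,
\begin{equation}\label{eqLip}
0\leq f(m)-f(m+\one_{ij})\leq1.
\end{equation}

\subsection{The interpolation steps}

\begin{lemma}\label{Lem_step}
Let $i\neq j$ and suppose that $m$ leaves at least $s\geq2$ free half-edges in each of $C_i$ and $C_j$. Then
$$f(m+\one_{ij})\geq\frac{f(m+\one_{ii})+f(m+\one_{jj})}2-\frac1s.$$
\end{lemma}
\begin{proof}
For a vertex $u$ let $c_u=\alpha(\G_m,w)-\alpha(\G_m-u,w)\in[0,1]$ be the cost of avoiding $u$.
The independent sets of $\G_m+uv$ are the independent sets of $\G_m$ that avoid $u$ or avoid $v$.
Hence, also for $u=v$,
$$\alpha(\G_m,w)-\alpha(\G_m+uv,w)=\min\{c_u,c_v\}=\int_0^1\one\{c_u>z\}\one\{c_v>z\}\,\mathrm dz.$$
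Let $N_i$ be the number of free half-edges in $C_i$ and let $X_i=X_i(z)$ be the fraction of them whose vertex $u$ satisfies $c_u>z$. Define $N_j,X_j$ likewise.
Then
\begin{align*}
f(m)-f(m+\one_{ij})&=\Erw\int_0^1X_iX_j\,\mathrm dz,\\
f(m)-f(m+\one_{ii})&=\Erw\int_0^1\Big(X_i^2-\frac{X_i(1-X_i)}{N_i-1}\Big)\mathrm dz\geq\Erw\int_0^1X_i^2\,\mathrm dz-\frac1s,
\end{align*}
and the second line holds for $j$ as well. Consequently,
\[f(m+\one_{ij})-\frac{f(m+\one_{ii})+f(m+\one_{jj})}2\geq\frac12\,\Erw\int_0^1(X_i-X_j)^2\,\mathrm dz-\frac1s\geq-\frac1s.\qedhere\]
\end{proof}

Let $m^*$ be the profile with $m^*_{ii}=\lfloor|C_i|/2\rfloor$ and $m^*_{ij}=0$ for $i\neq j$.

\begin{lemma}\label{Lem_walk}
Every profile $m$ satisfies $f(m)\geq f(m^*)-O(n^{2/3})$.
\end{lemma}
\begin{proof}
Let $s=\lceil n^{2/3}\rceil$.
We first create some room.
For each class in turn, remove $2s$ edges that meet it, or all of them if there are fewer.
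In the resulting profile $m^0$, each class that still meets an edge has at least $2s$ free half-edges.
By \eqref{eqLip}, $f(m)\geq f(m^0)-2sL$.

List the $T\leq\Delta n/2$ edges of $m^0$ that join distinct classes.
If the $\tau$th of them joins $C_i$ and $C_j$, toss a fair coin and let
$$m^\tau=m^{\tau-1}-\one_{ij}+\one_{ii}\qquad\mbox{or}\qquad m^\tau=m^{\tau-1}-\one_{ij}+\one_{jj}.$$
In each step that involves a given class, its number of free half-edges goes up or down by one with equal probability.
We stop at the first time $\theta$ at which one of these numbers has fallen $s$ below its initial value, or at $\theta=T$ if this does not happen earlier.
The maximal form of Azuma's inequality gives $\pr[\theta<T]\leq L\exp(-s^2/(\Delta n))$.

For $\tau\leq\theta$, Lemma~\ref{Lem_step} applies to the profile $m^{\tau-1}-\one_{ij}$.
Hence, $f(m^\tau)-\tau/s$, stopped at $\theta$, is a supermartingale, and $f(m^0)\geq\Erw f(m^\theta)-T/s$.
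If $\theta=T$, then $m^\theta\leq m^*$ entrywise, so $f(m^\theta)\geq f(m^*)$ by \eqref{eqLip}.
Altogether,
\[f(m)\geq f(m^*)-2sL-T/s-nL\exp(-s^2/(\Delta n))=f(m^*)-O(n^{2/3}).\qedhere\]
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_inter}}
Let $U_t$ be the set of vertices of $R$-type $t$, and let $d_t$ and $w_t$ be their common degree and weight.
Each of the $d_t$ classes that belong to $t$ contains exactly one half-edge of each vertex of $U_t$.
Hence, $\G_{m^*}$ is the disjoint union of copies of the multigraphs $\HH(|U_t|,d_t)$.
As there are boundedly many types, \eqref{eqMatchings} gives
$$f(m^*)=\sum_tw_t\,\Erw\,\alpha(\HH(|U_t|,d_t))=\sum_tw_t\alpha_{d_t}|U_t|+o(n)=\scal wa+o(n).$$
By Lemmas~\ref{Lem_cond} and~\ref{Lem_walk}, the expectation of $\alpha(\G,w)$ given the types and the profile is thus at least $\scal wa-o(n)$, uniformly in $w$ and in the conditioning.
A transposition changes $\alpha(\G,w)$ by at most two.
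So for every fixed $\eps>0$, \eqref{eqAzuma} applied to $\Gamma$ shows that
$$\scal wa-\alpha(\G,w)\leq\eps n$$
with conditional probability $1-\exp(-\Omega(n))$.
We take a union bound over the $O(1)$ vectors of $\mathcal W_R$ whose entries are multiples of $\eps$.
Rounding an arbitrary $w\in\mathcal W_R$ down to such a vector reduces $\scal wa$ by at most $\eps n$ and does not increase $\alpha(\G,w)$.
Hence, the maximum in Proposition~\ref{Prop_inter} is at most $2\eps n$ with probability $1-\exp(-\Omega(n))$.
Since it always lies in $[0,n]$ and $\eps$ is arbitrary, the assertion follows.\qed

\section{Exceptional vertices}\label{Sec_patch}

\noindent
In this section $\GG$ is one of the three models from Theorem~\ref{Thm_all}.
Set $K=2d$ for $\GG(n,d)$, $K=\max\{d,1\}$ for $\GG(n,d/n)$, and $K=2k$ for the lift of a graph on $k$ vertices.

\subsection{Small subgraphs}

\begin{lemma}\label{Lem_sparse}
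Let $0<\eta\leq1$ and $\kappa=(8K)^{-1/\eta}/(2K)$.
W.h.p.\ every set of $1\leq s\leq\kappa n$ vertices of $\GG$ spans fewer than $(1+\eta)s$ edges.
\end{lemma}
\begin{proof}
In the regular case it suffices to consider the configuration model.
In all three cases, any $j\leq n/(2K)$ given pairs of vertices are all adjacent with probability at most $(K/n)^j$.
For $j=\lceil(1+\eta)s\rceil\leq2s$, the expected number of $s$-sets that contain $j$ adjacent pairs is therefore at most
$$\binom ns\binom{\binom s2}j\Big(\frac Kn\Big)^j\leq\Big(\frac{\eul n}s\Big)^s\Big(\frac{\eul Ks}{2n}\Big)^j\leq(4K)^s\Big(\frac{2Ks}n\Big)^{\eta s}.$$
The last expression is at most $2^{-s}$ for $s\leq\kappa n$, and it tends to zero for each fixed $s$.
By dominated convergence the sum over $s$ tends to zero.
\end{proof}

\begin{lemma}\label{Lem_hom}
Let $\ell\geq3$ be odd.
Suppose that a graph $G$ has odd girth at least $\ell$ and that every set of $s\geq1$ vertices spans fewer than $(1+1/(3\ell))s$ edges.
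Then $G$ has $\ell$ independent sets such that every vertex lies in exactly $(\ell-1)/2$ of them.
\end{lemma}
\begin{proof}
It suffices to find a homomorphism from $G$ to the cycle of length $\ell$, because we can then pull back the $\ell$ rotations of a maximum independent set of the cycle.
Suppose that there is none, and let $F$ be a minimal subgraph without one.
Then $F$ is connected and has minimum degree at least two.
It is not a cycle, because even cycles and odd cycles of length at least $\ell$ admit such a homomorphism.

Thus, $F$ has $b\geq1$ vertices of degree at least three.
Its edges split into $p\geq3b/2$ paths, possibly closed, that connect these vertices through vertices of degree two.
Any two vertices of the $\ell$-cycle, equal or not, are joined by walks of every length at least $\ell-1$.
So if one of the $p$ paths had at least $\ell-1$ edges, we could delete its interior, find a homomorphism by minimality, and extend it.
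Hence, $|E(F)|\leq\ell p$ and
$$|E(F)|-|V(F)|=p-b\geq p/3\geq|E(F)|/(3\ell)\geq|V(F)|/(3\ell),$$
contrary to the assumption.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_patch}}
Fix an odd $\ell_0\geq\max\{3,2/\eps\}$ and take $\kappa$ from Lemma~\ref{Lem_sparse} with $\eta=1/(3\ell_0)$.
In each of the three models there is a constant $c$ such that $\sum_v(\deg v)^2\leq cn$ \whp\
Then, by Cauchy--Schwarz, any set $S$ has at most $\sqrt{cn|S|}$ neighbours.
Iterating this bound $\ell_0$ times, we find $\zeta>0$ such that \whp\ for every $B$ with $|B|\leq\zeta n$ the set
$$U=\{v:\dist(v,B)\leq\ell_0\}$$
has at most $\kappa n$ elements.

Let $\ell=\min\{g,\ell_0\}$.
By Lemmas~\ref{Lem_sparse} and~\ref{Lem_hom} there are independent sets $J_1,\ldots,J_\ell\subset U$ whose coverage on $U$ equals
$$\beta'=(\ell-1)/(2\ell)\geq\beta-1/(2\ell_0).$$
Let $I_1,\ldots,I_A$ be the given list.
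For $i\in[A]$, $j\in[\ell]$ and $r\in[\ell_0]$ form the set
$$\{v\in I_i:\dist(v,B)>r\}\cup\{v\in J_j:\dist(v,B)<r\}.$$
It is independent, because the vertices at distance $r$ from $B$ separate its two parts.
In the new list each $v\in B$ has coverage $\beta'$.
Any other vertex lies in the separating layer for at most one $r$, so its coverage is at least
$$(1-1/\ell_0)\min\{z_v,\beta'\}\geq\min\{z_v,\beta\}-\eps.$$
Repeating each set $\ell_0!/\ell$ times, we obtain a list of length $AQ_0$ with $Q_0=\ell_0\cdot\ell_0!$.\qed

\section{Asymptotics}\label{Sec_asymp}

\subsection{Proof of Corollary~\ref{Cor_reg}}
For large $d$ we have $1/\alpha_d\geq3\geq2g/(g-1)$ by \eqref{eqAlpha}.
Thus, the first assertion follows from Theorem~\ref{Thm_reg} and the value of $\alpha_d$ established in~\cite{DSS}.
Moreover, \eqref{eqAlpha} and \eqref{eqChi} show that \whp
$$\chi(\GG(n,d))-\chi_f(\GG(n,d))=\frac d2\Big(\frac1{\Lambda_d+o_d(1)}-\frac1{\Lambda_d+1+o_d(1)}\Big)=(1+o_d(1))\frac d{2\log^2d}.$$

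\subsection{Proof of Corollary~\ref{Cor_ER}}
Let $\GG=\GG(n,d/n)$ with $d$ large.
Frieze~\cite{Frieze} proved that $\alpha(\GG)=2(\Lambda_d+1+o_d(1))n/d$ \whp, so the lower bound follows from \eqref{eqLower}.

For the upper bound let $d'=\lceil d+d^{2/3}\rceil$ and let $S$ be the set of vertices of degree greater than $d'$.
The empirical degree distribution converges in probability to the Poisson distribution with mean $d$.
Hence, the Chernoff bound gives $|S|\leq2\exp(-d^{1/3}/3)n\leq n/(128d^3)$ \whp\
By Lemma~\ref{Lem_sparse} with $\eta=1/2$, every non-empty subgraph of $\GG[S]$ has a vertex of degree at most two, and so $\GG[S]$ is $3$-colourable.
Since $\alpha_{d'}\leq1/3$ and $(\alpha_j)_{j\geq0}$ is non-increasing, Theorem~\ref{Thm_all} gives $\chi_f(\GG-S)\leq1/\alpha_{d'}+1$ \whp\
Finally, $d'=(1+O(d^{-1/3}))d$ as $d\to\infty$, and therefore \eqref{eqAlpha} yields
$$\chi_f(\GG)\leq\chi_f(\GG-S)+\chi_f(\GG[S])\leq\frac1{\alpha_{d'}}+4=\frac d{2(\Lambda_d+1+o_d(1))}\qquad\mbox{\whp}$$

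\end{document}
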